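\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\tr}{\mathrm{tr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bX}{\mathbf{X}}

\begin{document}
\title[Free pressure of the Yang--Mills matrix model]{Free pressure of the Yang--Mills matrix model in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

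\begin{abstract}
The Yang--Mills matrix model with sufficiently many matrices is shown to have a large $N$ limit at every value of the coupling constant. Its free pressure converges, and its Gibbs ensembles converge to the only solution of its Schwinger--Dyson equation. The same is proved for the massless model with any large norm cut-off.
\end{abstract}
\maketitle

\section{Introduction}

Voiculescu \cite{V94} defined the free entropy $\chi$ as a growth rate of volumes of matricial microstates. Hiai \cite{Hiai} approached it from the side of statistical mechanics, by means of the \emph{free pressure} and its Legendre transform, and Hiai and Ueda \cite{HU} developed that approach for integrals over unitary orbits. In \cite[\S4]{HU} the limit of a Gibbs ensemble of matrices, when it exists, is identified with an \emph{equilibrium tracial state}. The existence of the limit has to be supplied from elsewhere. It is known for small perturbations of the Gaussian potential \cite{GMS06}, for suitably convex potentials \cite{GS,J20}, and for some solvable interactions \cite{G04}. For a general potential it is not even known whether the $\limsup$ in the definition of the pressure is a limit; see \cite{GHR,J26} for recent discussions.

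A basic example outside these classes is the \emph{Yang--Mills matrix model}, the ensemble of $d$ self-adjoint $N\times N$ matrices with density proportional to
\begin{equation}\label{YM}
\exp\Bigl(-N\,\mathrm{Tr}\Bigl(\frac12\sum_{i=1}^d B_i^2-\frac g4\sum_{i,j=1}^d[B_i,B_j]^2\Bigr)\Bigr),\qquad g>0 .
\end{equation}
Putting $m=(2dg)^{-1/2}$ and $B_i=m^{1/2}A_i$ turns the potential into
\begin{equation}\label{hm}
h_m=\frac m2\sum_{i=1}^d x_i^2-\frac1{4d}\sum_{i<j}[x_i,x_j]^2 ,
\end{equation}
which is not convex for any $m$. The massless case $m=0$, that is, infinite coupling, is the bosonic part of the IKKT model \cite{IKKT}. For $d=2$ the model was solved by Hoppe \cite{Hoppe} and by Kazakov, Kostov and Nekrasov \cite{KKN}, and Guionnet and Maurel-Segala \cite{GMS22} studied two matrices with a strong commutator interaction rigorously. For $d\ge3$, Austing and Wheater \cite{AW} determined when the massless integral is finite for fixed $N$, and Hotta, Nishimura and Tsuchiya \cite{HNT} gave a formal expansion in $1/d$. Such expansions, as well as the numerical bootstrap for multi-matrix models \cite{Lin,KZ}, take the large $N$ limit for granted. To our knowledge its existence has not been proved for any $d\geq3$ beyond weak coupling.

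The purpose of this paper is to prove it \emph{at all couplings} when $d$ exceeds an absolute constant $d_0$. We show (Theorem \ref{main}) that the free pressure of $h_m$ converges as $N\to\infty$, and that the empirical law of the matrices converges to a tracial state $\tau_m$, which is the only centered solution of the Schwinger--Dyson equation. It follows (Corollary \ref{cor}) that there is no first order transition in the coupling, that the $\mathrm O(d)$ symmetry is unbroken, and that the suitably rescaled matrices do not become commuting at strong coupling, in contrast with the case $d=2$ (cf.\ \cite{BHH}). The result has two limitations. The constant $d_0$ is very large, so nothing is proved for physical dimensions such as $d=10$. Also, for $m=0$, though not for $m>0$, we keep an operator norm cut-off, as in the definition of the free pressure in \cite{Hiai}.

We use the dictionary of \cite{Hiai,HU} in the opposite direction: we determine all equilibrium states first, and deduce the convergence of the ensembles from this. In \S2 we recall the variational principle, and observe that every equilibrium state solves the Schwinger--Dyson equation as soon as the pressure does not depend on the cut-off. The rest of the argument takes place at $N=\infty$. In \S3 we show that in any solution each variable is an operator-valued semicircular element over the others. Its covariance is controlled through a commutator identity due to Dabrowski \cite{Dab}. The main step is \S4, where we prove (Theorem \ref{apriori}) that all solutions obey a norm bound independent of $m$. No closeness to the Gaussian state is assumed there. In \S5 we prove uniqueness (Theorem \ref{unique}) by a free version of Dobrushin's method of minimal couplings \cite{Dob}. The influence of the other variables on a given one is not small, even for large $d$, but its main part turns out to have a favorable sign. In \S6 we return to random matrices.

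We use the following notation. We write $\cP=\mathbb C\langle x_1,\dots,x_d\rangle$ for the $*$-algebra of non-commutative polynomials in self-adjoint indeterminates, $\partial_i:\cP\to\cP\otimes\cP$ for the free difference quotients, and $\mathcal D_i$ for the cyclic derivatives. A \emph{law} is the tracial state on $\cP$ given by a $d$-tuple of bounded self-adjoint elements in a tracial $W^*$-probability space. The laws of tuples of norm at most $R$ form the weak$^*$ compact space $TS(\cC_R)$ of tracial states on the universal $C^*$-free product $\cC_R$ of $d$ copies of $C[-R,R]$. The normalized trace on $M_N(\mathbb C)$ is $\tr_N$. The set of self-adjoint matrices of norm at most $R$ is $M_N(\mathbb C)^{sa}_R$, and $\Lambda_N$ is the Lebesgue measure on $M_N(\mathbb C)^{sa}$ for the inner product $\mathrm{Tr}(AB)$. The law of a tuple $\bA$ of matrices is denoted by $\tau_\bA$.

\section{Free pressure and equilibrium tracial states}

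The material in this section is essentially known, see \cite{Hiai,HU,BD,JLS}. We need it along an arbitrary free ultrafilter $\omega$ on $\mathbb N$, and so we include short proofs.

For $h=h^*\in\cP$ and $R>0$, the \emph{Gibbs micro-ensemble} $\lambda^h_{R,N}$ is the probability measure
\[
\frac1{Z^h_{R,N}}\exp\bigl(-N^2\tau_\bA(h)\bigr)\,d\Lambda_N^{\otimes d}(\bA)\quad\text{on }(M_N(\mathbb C)^{sa}_R)^d .
\]
We set $\pi_{R,N}(h):=N^{-2}\log Z^h_{R,N}+\frac d2\log N$, which is bounded in $N$. The same notation is used for $R=\infty$ when the integral converges. For $\cO\subset TS(\cC_R)$ let $\Gamma_R(\cO;N)$ be the set of $\bA\in(M_N(\mathbb C)^{sa}_R)^d$ with $\tau_\bA\in\cO$.

\begin{definition}
For $R<\infty$ and $\tau\in TS(\cC_R)$ we define
\begin{align*}
\pi^\omega_R(h)&:=\lim_{N\to\omega}\pi_{R,N}(h),\\
\chi^\omega_R(\tau)&:=\inf_{\cO}\lim_{N\to\omega}\Bigl(\frac1{N^2}\log\Lambda_N^{\otimes d}(\Gamma_R(\cO;N))+\frac d2\log N\Bigr),
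\end{align*}
where $\cO$ runs over the open neighborhoods of $\tau$. We call $\tau$ an \emph{$\omega$-equilibrium state} for $(h,R)$ if $\chi^\omega_R(\tau)=\tau(h)+\pi_R^\omega(h)$.
\end{definition}

\begin{lemma}\label{var}
We have $\pi^\omega_R(h)=\max\{\chi^\omega_R(\tau)-\tau(h)\mid\tau\in TS(\cC_R)\}$. If an open set $\cO$ contains all the $\omega$-equilibrium states for $(h,R)$, then $\lim_{N\to\omega}\lambda^h_{R,N}(\Gamma_R(\cO;N))=1$.
\end{lemma}
\begin{proof}
The function $\chi^\omega_R$ is upper semicontinuous. Restricting the integral $Z^h_{R,N}$ to small neighborhoods of $\tau$ gives $\pi_R^\omega(h)\ge\chi^\omega_R(\tau)-\tau(h)$. Covering a closed set $\mathcal F$ by finitely many small neighborhoods gives
\[
\pi_R^\omega(h)+\lim_{N\to\omega}\frac1{N^2}\log\lambda^h_{R,N}(\Gamma_R(\mathcal F;N))\le\max_{\tau\in\mathcal F}\bigl(\chi^\omega_R(\tau)-\tau(h)\bigr).
\]
Apply this to the whole space and to the complement of $\cO$.
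\end{proof}

The next lemma is \cite[Proposition 2.4]{V94} along $\omega$.

\begin{lemma}\label{cut}
If $\tau$ is the law of $\bX$ and $\max_i\|X_i\|<R\le R'$, then $\chi^\omega_R(\tau)=\chi^\omega_{R'}(\tau)$.
\end{lemma}
\begin{proof}
Only the inequality $\ge$ needs proof. Take $r$ with $\max_i\|X_i\|<r<R$, and a piecewise linear bijection $f:[-R',R']\to[-R,R]$ which is the identity on $[-r,r]$ and has slopes in $[\kappa,1]$, where $\kappa>0$. Let $\varepsilon>0$. If $\tau_\bA$ is close enough to $\tau$, then each $A_i$ has at most $\varepsilon N$ eigenvalues outside $[-r,r]$. On such tuples the injective map $\bA\mapsto(f(A_i))_{i=1}^d$ moves each matrix by at most $R'\sqrt\varepsilon$ in the normalized $2$-norm. Its Jacobian is a product of divided differences of $f$, and is at least $\kappa^{2\varepsilon dN^2}$. Let $\varepsilon\searrow0$.
\end{proof}

A law $\tau$ solves the \emph{Schwinger--Dyson equation} for $h$ if
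\begin{equation}\label{SD}
\tau((\mathcal D_ih)\,p)=(\tau\otimes\tau)(\partial_ip),\qquad p\in\cP,\ 1\le i\le d .
\end{equation}

\begin{proposition}\label{eqSD}
If $\pi^\omega_R(h)=\pi^\omega_{R+1}(h)$, then every $\omega$-equilibrium state $\tau$ for $(h,R)$ solves \eqref{SD}.
\end{proposition}
\begin{proof}
Fix $i$ and $p=p^*\in\cP$. For real $t$ small enough, independently of $N$, replacing $A_i$ with $A_i+tp(\bA)$ maps $(M_N(\mathbb C)^{sa}_R)^d$ injectively into $(M_N(\mathbb C)^{sa}_{R+1})^d$. The logarithm of the Jacobian is $N^2\bigl(t(\tau_\bA\otimes\tau_\bA)(\partial_ip)+O(t^2)\bigr)$, and $\tau_\bA(h)$ changes by $t\tau_\bA((\mathcal D_ih)p)+O(t^2)$, uniformly in $N$ and $\bA$. Changing variables on small neighborhoods of $\tau$ we get
\[
\pi^\omega_{R+1}(h)\ge\chi^\omega_R(\tau)-\tau(h)+t\bigl((\tau\otimes\tau)(\partial_ip)-\tau((\mathcal D_ih)p)\bigr)-O(t^2).
\]
Since $\chi^\omega_R(\tau)-\tau(h)=\pi^\omega_{R+1}(h)$ and $t$ may have either sign, the coefficient of $t$ vanishes.
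\end{proof}

\section{Solutions of the Schwinger--Dyson equation}

\subsection{Notational conventions}
From now on $m\ge0$, and a \emph{solution} means a law that solves \eqref{SD} for $h_m$. It is \emph{centered} if $\tau(x_i)=0$ for all $i$. This is automatic for $m>0$, as is seen by taking $p=1$. For $m=0$ the equation is invariant under translation of the variables by real scalars.

Throughout \S\S3--4 we fix a centered solution, realized by a tuple $\bX$ that generates a tracial $W^*$-probability space $(\cM,\tau)$. Polynomials are evaluated at $\bX$ without further comment. For $J\subset\{1,\dots,d\}$ let $\cP_J$ be the algebra of polynomials in the variables $x_j$, $j\in J$, and let $\cM_J:=W^*(X_j:j\in J)$. We write $\cB_i:=W^*(X_j:j\ne i)$.

Inner products are linear in the first variable. We identify $L^2(\cM)\otimes L^2(\cM)$ with $L^2(\cM\bar\otimes\cM^\op)$, and write $(a\otimes b)\#y:=ayb$. Put
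\[
D_j:=X_j\otimes1-1\otimes X_j,\qquad K_i:=m+\frac1{2d}\sum_{j\ne i}D_j^2\ \in\ \cB_i\otimes_{\min}\cB_i^\op .
\]
Then
\[
\xi_i:=\mathcal D_ih_m=mX_i+\frac1{2d}\sum_{j\ne i}[X_j,[X_j,X_i]]=K_i\#X_i ,
\]
and \eqref{SD} says that $\partial_i^*(1\otimes1)=\xi_i$. More generally, by \cite[\S4]{V98},
\begin{equation}\label{adj}
\partial_i^*(a\otimes b)=a\xi_ib-(\id\otimes\tau)(\partial_ia)\,b-a\,(\tau\otimes\id)(\partial_ib),\qquad a,b\in\cP .
\end{equation}
We also put
\begin{equation}\label{QT}
Q:=\frac1d\sum_{j=1}^dX_j^2,\qquad Q_i:=Q-\frac1dX_i^2,\qquad\Theta_i:=\frac1d\sum_{j\ne i}X_j\otimes X_j ,
\end{equation}
so that
\begin{equation}\label{K}
K_i=m+\tfrac12(Q_i\otimes1+1\otimes Q_i)-\Theta_i .
\end{equation}
Finally let $L:=m+\|Q\|$. Note that $L>0$, because $\tau(\xi_iX_i)=1$.

\subsection{A commutator identity}
Let $\rho_j$ be right multiplication by $X_j$ on $L^2(\cM)$, let $P_1$ be the projection onto $\mathbb C1$, and let $T_j:=(\id\otimes\tau)\circ\partial_j$ on $\cP$. The next lemma and its use to produce a spectral gap go back to Dabrowski \cite{Dab}. We need the precise constants, which are easy to obtain here.

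\begin{lemma}\label{T}
Each $T_j$ defines a bounded operator on $L^2(\cM)$, and
\[
\|T_j\|\le L^{1/2},\qquad\|\xi_j\|\le2L^{1/2}.
\]
For every non-empty $J$ the operators $T_j$, $j\in J$, leave $L^2(\cM_J)$ invariant, and
\begin{equation}\label{comm}
\sum_{j\in J}[T_j,\rho_j]=(|J|-1)1+P_1\quad\text{on }L^2(\cM_J).
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{adj}, $T_j$ has the formal adjoint $T_j^*a=\partial_j^*(a\otimes1)=a\xi_j-T_ja$ on $\cP$. The equation \eqref{SD} and the coassociativity of $\partial_j$ give
\[
(\id\otimes\tau)\bigl((\partial_ja)\cdot\xi_j\bigr)=(\id\otimes\tau\otimes\tau)(\id\otimes\partial_j)\partial_ja=T_j^2a ,
\]
where $(y\otimes z)\cdot b:=y\otimes zb$. By the Leibniz rule,
\[
T_jT_j^*a=T_j(a\xi_j)-T_j^2a=a\,T_j\xi_j .
\]
As $\partial_j\xi_j=K_j$ and the solution is centered, $T_j\xi_j=m+\frac12(Q_j+\tau(Q_j))$, which lies between $0$ and $L$. Hence $\|T_j^*a\|_2^2\le L\|a\|_2^2$. Thus $T_j^*$ and $T_j$ are bounded by $L^{1/2}$. Right multiplication by $\xi_j$ is $T_j+T_j^*$, and so $\|\xi_j\|\le2L^{1/2}$.

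Clearly $T_j\cP_J\subset\cP_J$. For $p\in\cP_J$, a telescoping sum shows that inserting $x_j\otimes1-1\otimes x_j$ between the two legs of $\partial_jp$ and summing over $j\in J$ gives $p\otimes1-1\otimes p$. Applying $\id\otimes\tau$ and using traciality we obtain
\[
\sum_{j\in J}\Bigl((T_jp)X_j-(\id\otimes\tau)\bigl((\partial_jp)\cdot X_j\bigr)\Bigr)=p-\tau(p).
\]
Since $(\id\otimes\tau)((\partial_jp)\cdot X_j)=T_j(pX_j)-p$, this is \eqref{comm}.
\end{proof}

\begin{proposition}\label{gap}
If $|J|=n\ge2$, then
\[
\sum_{j\in J}D_j^2\ge\frac{(n-1)^2}{4nL}\quad\text{in }\cM\bar\otimes\cM^\op .
\]
In particular $K_i\ge1/(9L)$ for all $i$ when $d\ge30$.
\end{proposition}
\begin{proof}
It suffices to work on $L^2(\cM)\otimes L^2(\cM_J)$, where $\cM\bar\otimes\cM_J^\op$ acts faithfully and $D_j=X_j\otimes1-1\otimes\rho_j$. By \eqref{comm}, $\sum_{j\in J}[D_j,1\otimes T_j]\ge n-1$. So for every vector $\zeta$,
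\[
(n-1)\|\zeta\|^2\le2L^{1/2}\|\zeta\|\sum_{j\in J}\|D_j\zeta\|\le2(nL)^{1/2}\|\zeta\|\Bigl(\sum_{j\in J}\|D_j\zeta\|^2\Bigr)^{1/2}.
\]
For the last assertion take $n=d-1$, and note that $(d-2)^2/(8d(d-1))\ge1/9$ if $d\ge30$.
\end{proof}

Let $A=A^*$ be in the algebraic tensor product $\cP_J\otimes\cP_J^\op$, and let $\widehat A$ be the bounded self-adjoint operator $y\mapsto A\#y$ on $L^2(\cM)$. If $j\notin J$, then $\partial_j$ is a $\cP_J$-bimodule map. Hence
\begin{equation}\label{inter}
\langle f(\widehat A)\,\partial_j^*\zeta,p\rangle=\langle f(A)\zeta,\partial_jp\rangle,\qquad\zeta\in\cP\otimes\cP,\ p\in\cP ,
\end{equation}
for all polynomials $f$, and by approximation for all continuous functions $f$ on $\mathbb R$. The following lemma is needed only for $m=0$.

\begin{lemma}\label{irr}
Assume $d\ge4$. If $z\in L^2(\cM)$ commutes with $X_l$ for all $l\ne i$, then $z\in\mathbb C1$.
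\end{lemma}
\begin{proof}
Fix any $j$, and let $J=\{1,\dots,d\}\setminus\{i,j\}$ and $A=\sum_{l\in J}D_l^2$. By Proposition \ref{gap} there is a continuous real function $f$ with $f(0)=1$ and $f(A)=0$. Then $f(\widehat A)\partial_j^*\zeta=0$ by \eqref{inter}, while $f(\widehat A)z=z$. Hence $z$ is orthogonal to $\partial_j^*(\cP\otimes\cP)$, for every $j$. On the other hand, the adjoint of \eqref{comm} for $J=\{1,\dots,d\}$, together with \eqref{adj}, gives
\[
p-\tau(p)=\sum_{j=1}^d\bigl(p-(T_j^*p)X_j+T_j^*(pX_j)\bigr)=\sum_{j=1}^d\partial_j^*(pX_j\otimes1-p\otimes X_j).
\]
Thus $z$ is orthogonal to $p-\tau(p)$ for all $p\in\cP$.
\end{proof}

\subsection{Conditional semicircularity}
We recall some standard facts, see \cite{BS,Sh}. Let $\cB$ be a tracial von Neumann algebra, and let $s,s'$ be standard semicircular elements such that $\cB,s,s'$ are free. The map $A\mapsto A\#s$ extends to $\cB\otimes_{\min}\cB^\op$, and
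\begin{equation}\label{semi}
\begin{gathered}
\|A\#s\|\le2\|A\|,\qquad\|A\#s\|_2=\|A\|_2,\\
E_\cB(A\#s)=0,\qquad E_\cB\bigl((A\#s)(A\#s)^*\bigr)=(\id\otimes\tau)(AA^*).
\end{gathered}
\end{equation}
Call $A$ \emph{real} if it is self-adjoint and fixed by the flip $a\otimes b\mapsto b\otimes a$, which is a trace-preserving anti-automorphism. Real continuous functions of a real element are real, and $A\#s$ is self-adjoint for real $A$. If $A,A'$ are real, then $Y=A\#s+A'\#s'$ satisfies the Wick formula
\begin{equation}\label{wick}
\langle Y,p(Y)\rangle=\langle A^2+A'^2,(\partial p)(Y)\rangle
\end{equation}
for all polynomials $p$ in one variable with coefficients in $\cB$. By induction on the degree of $p$, this formula determines the joint law of $Y$ and $\cB$.

\begin{proposition}\label{DLR}
Assume $d\ge4$, and let $s$ be a standard semicircular element free from $\cB_i$. Then $X_i$ and $K_i^{-1/2}\#s$ have the same joint law with $\cB_i$. In particular $\tau(X_iX_j)=0$ for $i\ne j$, and $\|X_i\|\le2\|K_i^{-1}\|^{1/2}$.
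\end{proposition}
\begin{proof}
The element $K_i$ is real, and it is invertible by Proposition \ref{gap}. Apply \eqref{inter} with $A=K_i$, $j=i$, $\zeta=1\otimes1$, and with $f_k(t)=1/\max(t,1/k)$. Since $\partial_i^*(1\otimes1)=\widehat K_iX_i$, we get for large $k$
\[
\langle f_k(\widehat K_i)\widehat K_iX_i,p\rangle=\langle K_i^{-1},\partial_ip\rangle,\qquad p\in\cP .
\]
The operator $\widehat K_i$ is positive. Its kernel is contained in $\mathbb C1$ by Lemma \ref{irr}, and so it is orthogonal to $X_i$. Letting $k\to\infty$ we obtain $\langle X_i,p\rangle=\langle K_i^{-1},\partial_ip\rangle$. This is \eqref{wick} with $A=K_i^{-1/2}$ and $A'=0$, for coefficients in the polynomial algebra of $(X_j)_{j\neq i}$. As $K_i^{-1}$ is a norm limit of tensors of such polynomials, induction on the degree in $x_i$ shows that all joint moments agree. The last assertions follow from \eqref{semi}.
\end{proof}

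\section{Estimates independent of the mass}

Proposition \ref{DLR} describes each variable given all the others. This is enough to dominate the whole tuple by a free semicircular family.

\begin{lemma}\label{khin}
Assume $d\ge4$ and $K_j\ge\gamma>0$ for all $j$. Then for self-adjoint elements $a_1,\dots,a_d$ of any von Neumann algebra,
\[
\Bigl\|\sum_{j=1}^dX_j\otimes a_j\Bigr\|\le2\gamma^{-1/2}\Bigl\|\sum_{j=1}^da_j^2\Bigr\|^{1/2}.
\]
\end{lemma}
\begin{proof}
Let $s_1,\dots,s_d$ be a free semicircular family free from $\cM$, and put
\[
W_k:=\sum_{j\le k}X_j\otimes a_j+\gamma^{-1/2}\sum_{j>k}s_j\otimes a_j,\qquad0\le k\le d .
\]
We claim that $\|W_k\|\le\|W_{k-1}\|$. Let $\cB:=\cB_k\vee W^*(s_{k+1},\dots,s_d)$, and take $s,s'$ as in \S\S3.3 for this $\cB$. By Proposition \ref{DLR}, the element $Y:=K_k^{-1/2}\#s$ has the same joint law with $\cB$ as $X_k$. By \eqref{wick}, the element
\[
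Y':=Y+(\gamma^{-1}-K_k^{-1})^{1/2}\#s'
\]
has the same joint law with $\cB$ as $\gamma^{-1/2}s_k$. The conditional expectation $E$ onto $\cB\vee W^*(s)$ sends $Y'$ to $Y$. Thus the contraction $E\otimes\id$ sends a copy of $W_{k-1}$ to a copy of $W_k$, which proves the claim.

Finally, writing $s_j=\ell_j+\ell_j^*$ with isometries $\ell_j$ having orthogonal ranges, we see that $\|W_0\|\le2\gamma^{-1/2}\|\sum_ja_j^2\|^{1/2}$.
\end{proof}

\begin{theorem}\label{apriori}
Assume $d\ge2\cdot10^5$. For every $m\ge0$, every centered solution satisfies
\[
K_i\ge\frac1{117},\qquad\|X_i\|<22,\qquad1\le i\le d .
\]
\end{theorem}
\begin{proof}
Since $2\sqrt{117}<22$, the second bound follows from the first by Proposition \ref{DLR}. The first is trivial if $m\ge1$. By Proposition \ref{gap} it is therefore enough to show that $L\le13$ when $m\le1$.

Propositions \ref{gap} and \ref{DLR} give $\|K_i^{-1/2}\|\le3L^{1/2}$ and $\|X_i\|\le6L^{1/2}$. Apply Lemma \ref{khin} with $\gamma=1/(9L)$, with $a_j=X_j\in\cM^\op$ for $j\ne i$, and with $a_i=0$. This yields
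\[
\|\Theta_i\|\le\frac1d\cdot6L^{1/2}(d\|Q\|)^{1/2}\le\frac{6L}{\sqrt d}.
\]
Now $\Theta_i$ involves only the variables $X_j$ with $j\ne i$. So, by Proposition \ref{DLR}, $\Theta_i\#X_i$ has the same distribution as $(\Theta_iK_i^{-1/2})\#s$, and \eqref{semi} gives
\[
\|\Theta_i\#X_i\|\le36L^{3/2}/\sqrt d .
\]
By \eqref{QT} and \eqref{K},
\[
F_i:=mX_i+\tfrac12(QX_i+X_iQ)=\xi_i+\Theta_i\#X_i+\tfrac1dX_i^3 .
\]
Together with Lemma \ref{T}, these estimates show that
\[
\|F_i\|\le2L^{1/2}+\varepsilon L^{3/2},\qquad\varepsilon:=\frac{36}{\sqrt d}+\frac{216}d\le\frac1{8\sqrt2}.
\]
On the other hand,
\[
\frac1d\sum_{i=1}^dX_iF_i=mQ+\frac1{2d}\sum_{i=1}^dX_iQX_i+\frac12Q^2\ge\frac12Q^2 .
\]
By the Cauchy--Schwarz inequality for rows and columns, the left-hand side has norm at most $\|Q\|^{1/2}\max_i\|F_i\|$. If $\|Q\|\le1$, then $L\le2$ and we are done. Otherwise $L\le2\|Q\|$, and hence
\[
\tfrac12\|Q\|^2\le2\sqrt2\,\|Q\|+2\sqrt2\,\varepsilon\|Q\|^2\le2\sqrt2\,\|Q\|+\tfrac14\|Q\|^2 .
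\]
Thus $\|Q\|\le8\sqrt2<12$ and $L\le13$.
\end{proof}

\begin{remark}
The bounds $\|K_i^{-1}\|\le9L$ and $\|X_i\|^2\le4\|K_i^{-1}\|$ by themselves give only $\|Q\|\le36(m+\|Q\|)$, which says nothing. The gain comes from the factor $d^{-1/2}$ in the bound for $\Theta_i$. For $d=2$, Proposition \ref{gap} gives no lower bound for $K_i$. This is consistent with the commuting strong coupling limit of Hoppe's model.
\end{remark}

\section{Uniqueness of the solution}

\begin{theorem}\label{unique}
There is an absolute constant $d_0$ such that, for all $d\ge d_0$ and all $m\ge0$, there is at most one centered solution.
\end{theorem}
\begin{proof}
We may assume $d\ge2\cdot10^5$, so that Theorem \ref{apriori} applies. Let two centered solutions be given. A \emph{coupling} is a pair of tuples $\bX,\bX'$ in a tracial $W^*$-probability space $(\mathcal N,\tau)$ which have these two laws. Objects attached to $\bX'$ carry a prime. For a coupling put
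\[
\delta^2:=\frac1d\sum_{i=1}^d\|X_i-X_i'\|_2^2,\qquad\Delta:=Q-Q',\qquad r:=\|\Delta\|_2 .
\]
The joint laws of couplings form a non-empty weak$^*$ compact set. We can thus choose a coupling which minimizes
\[
\Phi:=\alpha\delta^2+r^2 ,
\]
where $\alpha>0$ is an absolute constant to be fixed below. We will show that $\delta=0$.

Let $s$ be a standard semicircular element free from $\mathcal N$, and put
\[
Y_i:=K_i^{-1/2}\#s,\qquad Y_i':=(K_i')^{-1/2}\#s .
\]
These elements have norm at most $22$. By Proposition \ref{DLR}, replacing the single pair $(X_i,X_i')$ with $(Y_i,Y_i')$ gives another coupling. Write $\Phi_i$ for its value of $\Phi$. With $w_i:=X_i^2-X_i'^2$ and $v_i:=Y_i^2-Y_i'^2$, the replacement changes $\Delta$ into $\Delta+(v_i-w_i)/d$. Since $\frac1d\sum_iw_i=\Delta$, minimality gives
\begin{equation}\label{min}
\begin{aligned}
0\le\sum_{i=1}^d(\Phi_i-\Phi)
={}&\alpha\Bigl(\frac1d\sum_{i=1}^d\|Y_i-Y_i'\|_2^2-\delta^2\Bigr)\\
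&+\frac2d\sum_{i=1}^d\tau(\Delta v_i)-2r^2+\frac1{d^2}\sum_{i=1}^d\|v_i-w_i\|_2^2 .
\end{aligned}
\end{equation}

We estimate the terms on the right. Let $\widetilde\Delta:=\frac12(\Delta\otimes1+1\otimes\Delta)$, so that $\|\widetilde\Delta\|_2\le r$. By \eqref{K},
\[
K_i-K_i'=\widetilde\Delta-H_i,\qquad H_i:=\Theta_i-\Theta_i'+\frac1{2d}(w_i\otimes1+1\otimes w_i).
\]
The $X_j$ are mutually orthogonal in $L^2$, and so are the $X_j'$. Therefore
\[
\|\Theta_i-\Theta_i'\|_2\le\frac1d\Bigl\|\sum_{j\ne i}(X_j-X_j')\otimes X_j\Bigr\|_2+\frac1d\Bigl\|\sum_{j\ne i}X_j'\otimes(X_j-X_j')\Bigr\|_2\le\frac{44\delta}{\sqrt d}.
\]
Also $\|w_i\|_2\le44\|X_i-X_i'\|_2\le44\sqrt d\,\delta$. Hence
\[
\|H_i\|_2\le e:=\frac{88\delta}{\sqrt d},\qquad\|K_i-K_i'\|_2\le r+e .
\]
A Lipschitz function acts on self-adjoint elements as a Lipschitz map for $\|\cdot\|_2$, with the same constant. So Theorem \ref{apriori} and \eqref{semi} give an absolute constant $C$ with
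\begin{equation}\label{lip}
\max\bigl\{\|Y_i-Y_i'\|_2,\ \|v_i\|_2,\ \|K_i^{-1}-(K_i')^{-1}\|_2\bigr\}\le C(r+e).
\end{equation}

The resulting bound $\tau(\Delta v_i)\le Cr(r+e)$ is too weak, and here we use a sign. By \eqref{semi} and the flip invariance of $K_i$ and $K_i'$,
\[
\tau(\Delta v_i)=(\tau\otimes\tau)\bigl((\Delta\otimes1)(K_i^{-1}-(K_i')^{-1})\bigr)=(\tau\otimes\tau)\bigl(\widetilde\Delta\,(K_i^{-1}-(K_i')^{-1})\bigr).
\]
Substitute $\widetilde\Delta=(K_i-K_i')+H_i$. The first summand contributes
\[
-(\tau\otimes\tau)\bigl((K_i-K_i')K_i^{-1}(K_i-K_i')(K_i')^{-1}\bigr)\le0 ,
\]
because $K_i$ and $K_i'$ are positive. It follows that
\begin{equation}\label{sign}
\tau(\Delta v_i)\le Ce(r+e).
\end{equation}

Inserting \eqref{lip}, \eqref{sign} and $\frac1d\sum_i\|w_i\|_2^2\le44^2\delta^2$ into \eqref{min}, we get
\[
0\le\alpha C^2(r+e)^2-\alpha\delta^2+2Ce(r+e)-2r^2+\frac2d\bigl(C^2(r+e)^2+44^2\delta^2\bigr).
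\]
Now fix $\alpha:=1/(4C^2)$. Then $\alpha C^2(r+e)^2\le\frac12(r^2+e^2)$, and moreover $2Cer\le\frac12r^2+2C^2e^2$. Since $e^2=88^2\delta^2/d$, there is an absolute constant $C'$ such that
\[
0\le-\Bigl(1-\frac{C'}d\Bigr)r^2-\Bigl(\alpha-\frac{C'}d\Bigr)\delta^2 .
\]
If $d>C'\max(1,\alpha^{-1})$, this forces $\delta=0$, and the two laws coincide.
\end{proof}

\section{Large $N$ limit of the Gibbs micro-ensembles}

We take $d_0\ge2\cdot10^5$ as in Theorem \ref{unique}. For a tuple $\bA$ of matrices we write $\bA^\circ:=(A_i-\tr_N(A_i)1)_{i=1}^d$. The model \eqref{YM} is the case $m>0$, $R=\infty$ of the next theorem.

\begin{theorem}\label{main}
Let $d\ge d_0$. For every $m\ge0$ the Schwinger--Dyson equation for $h_m$ has exactly one centered solution $\tau_m$, and $m\mapsto\tau_m$ is weak$^*$ continuous on $[0,\infty)$. Let $R\ge22$, where $R=\infty$ is allowed if $m>0$. Then the following hold.
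\begin{itemize}
\item[(1)] The limit $\pi(m):=\lim_{N\to\infty}\pi_{R,N}(h_m)$ exists and is independent of $R$. We have
\begin{equation}\label{formula}
\pi(m)=\frac d2\log\frac{2\pi}m+\frac d2\int_m^\infty\Bigl(\tau_u(x_1^2)-\frac1u\Bigr)du\qquad(m>0),
\end{equation}
and $\pi(0)=\lim_{m\searrow0}\pi(m)$.
\item[(2)] If $\bA$ is distributed according to $\lambda^{h_m}_{R,N}$, then for every $p\in\cP$,
\[
\tr_N(p(\bA^\circ))\longrightarrow\tau_m(p)\quad\text{in }L^1\text{ as }N\to\infty .
\]
For $m>0$ the same holds with $\bA$ in place of $\bA^\circ$.
\item[(3)] If $R<\infty$, then $\chi^\omega_R(\tau_m)=\tau_m(h_m)+\pi(m)$ for every free ultrafilter $\omega$.
\end{itemize}
\end{theorem}
\begin{proof}
Let first $m>0$, and put $R_m:=\max(22,3/\sqrt m)$. Under $\lambda^{h_m}_{\infty,N}$, the conditional law of $A_i$ given the other matrices is a centered Gaussian law with density proportional to
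\[
\exp\Bigl(-\frac N2\,\mathrm{Tr}\Bigl(mA_i^2-\frac1{2d}\sum_{j\ne i}[A_j,A_i]^2\Bigr)\Bigr).
\]
Its covariance is dominated by that of $m^{-1/2}G_N$, where $G_N$ is a standard GUE matrix. Anderson's inequality \cite{And} says that enlarging the covariance of a centered Gaussian law can only decrease the measure of a symmetric convex set. Hence
\[
\lambda^{h_m}_{\infty,N}(\|A_i\|>t)\le\mathbb P(\|G_N\|>t\sqrt m),\qquad t>0.
\]
By the standard tail bounds for $\|G_N\|$, all moments of $\|A_i\|$ are bounded in $N$, and
\begin{equation}\label{nocut}
Z^{h_m}_{R,N}/Z^{h_m}_{\infty,N}\longrightarrow1\qquad\text{for }R\ge R_m .
\end{equation}
In particular $\pi^\omega_R(h_m)=\pi^\omega_{R+1}(h_m)$ for such $R$ and for every $\omega$. By Lemma \ref{var} and Proposition \ref{eqSD}, $\omega$-equilibrium states for $(h_m,R)$ exist and are solutions. By Theorem \ref{unique} there is therefore exactly one solution $\tau_m$, and it is the only $\omega$-equilibrium state, whatever $\omega$ is. Lemma \ref{var} now shows that $\tau_\bA\to\tau_m$ in probability along every $\omega$, and hence as $N\to\infty$. With \eqref{nocut} and the moment bounds, this proves (2) for $R_m\le R\le\infty$.

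Next, $\frac{\partial}{\partial u}\pi_{\infty,N}(h_u)=-\frac d2\,\mathbb E\,\tr_N(A_1^2)$ for $u>0$, where the expectation is taken under $\lambda^{h_u}_{\infty,N}$. This is bounded in absolute value by $d/(2u)$, and it converges to $-\frac d2\tau_u(x_1^2)$. Moreover
\[
\pi_{\infty,N}(h_u)-\frac d2\log\frac{2\pi}u=\frac1{N^2}\log\mathbb E\exp\bigl(-N^2u^{-2}\tau_{\mathbf G}(h_0)\bigr),
\]
where $\mathbf G$ is a tuple of independent standard GUE matrices. Since $\tau_{\mathbf G}(h_0)\ge0$, Jensen's inequality puts the right-hand side in $[-C_du^{-2},0]$, with $C_d$ independent of $N$. Integrate the derivative from $m$ to $u$, let $N\to\infty$, and then let $u\to\infty$. This shows that $\pi_{\infty,N}(h_m)$ converges to the right-hand side of \eqref{formula}, which we call $\pi(m)$.

Now let $22\le R<\infty$ be arbitrary, and let $R'=\max(R,R_m)$. By Theorem \ref{apriori} and Lemma \ref{cut}, $\chi^\omega_R(\tau_m)=\chi^\omega_{R'}(\tau_m)$. So
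\[
\pi(m)\ge\pi^\omega_R(h_m)\ge\chi^\omega_R(\tau_m)-\tau_m(h_m)=\pi^\omega_{R'}(h_m)=\pi(m).
\]
This proves (1) and (3) for $m>0$. Since $|\pi_{R,N}(h_m)-\pi_{R,N}(h_0)|\le mdR^2/2$, it also proves (1) for $m=0$.

We now know that $\pi_R^\omega(h_m)=\pi^\omega_{R+1}(h_m)$ for all $m\ge0$, all finite $R\ge22$ and all $\omega$. By Proposition \ref{eqSD}, every $\omega$-equilibrium state for $(h_m,R)$ is a solution. For $m>0$ it is thus $\tau_m$. For $m=0$, centering it gives a centered solution; so $\tau_0$ exists, it is unique by Theorem \ref{unique}, and every $\omega$-equilibrium state is a translate of it. Lemma \ref{var} gives (2) in all the remaining cases.

Finally, the pairs $(m,\tau_m)$ form a closed subset of $[0,\infty)\times TS(\cC_{22})$, because \eqref{SD} and centering are closed conditions. By compactness $m\mapsto\tau_m$ is continuous. The upper semicontinuity of $\chi^\omega_R$ then gives $\chi^\omega_R(\tau_0)\ge\tau_0(h_0)+\pi(0)$, and the reverse inequality is contained in Lemma \ref{var}. This is (3) for $m=0$.
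\end{proof}

\begin{corollary}\label{cor}
Let $d\ge d_0$, and let $\bX$ have the law $\tau_m$.
\begin{itemize}
\item[(1)] The function $\pi$ is continuously differentiable on $[0,\infty)$, and $\pi'(m)=-\frac d2\tau_m(x_1^2)$.
\item[(2)] The law $\tau_m$ is invariant under the linear action of $\mathrm O(d)$ on the variables.
\item[(3)] For $m=0$ we have $\|[X_i,X_j]\|_2^2=2d/(d-1)$ whenever $i\ne j$.
\item[(4)] Let $q_m>0$ be defined by $q_m(m+q_m)=1$. Then $\tau_m(x_1^2)=q_m+O(d^{-1/2})$. Moreover, in a larger tracial $W^*$-probability space, $X_i$ is within $2$-norm distance $O(d^{-1/4})$ of a semicircular element of variance $q_m$ that is free from $(X_j)_{j\ne i}$. The implied constants are absolute.
\end{itemize}
\end{corollary}
\begin{proof}
(1) follows from \eqref{formula} and the continuity of $m\mapsto\tau_m$.

(2) The action of $\mathrm O(d)$ fixes $h_m$, and so it maps centered solutions to centered solutions.

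(3) Taking $p=x_i$ in \eqref{SD} gives $\frac1{2d}\sum_{j\ne i}\|[X_i,X_j]\|_2^2=1$. All the terms are equal by (2).

(4) Put $q:=\tau(X_i^2)=\tau(Q)$. By Theorem \ref{apriori} and the orthogonality of the $X_j$, we have $\|\Theta_i\|_2=O(d^{-1/2})$. By Proposition \ref{DLR}, $\|\Theta_i\#X_i\|_2=\|\Theta_iK_i^{-1/2}\|_2=O(d^{-1/2})$. Averaging the identities $\tau(\xi_iX_i)=1$ over $i$ and using \eqref{K}, we get
\[
q(m+q)+\|Q-q\|_2^2=mq+\tau(Q^2)=1+O(d^{-1/2}).
\]
By Jensen's inequality,
\[
q=(\tau\otimes\tau)(K_i^{-1})\ge\frac1{(\tau\otimes\tau)(K_i)}\ge\frac1{m+q}.
\]
Hence $\|Q-q\|_2^2=O(d^{-1/2})$ and $q\geq q_m$. As $m+2q_m\ge2$, it also follows that $q-q_m=O(d^{-1/2})$. Therefore $\|K_i-q_m^{-1}\|_2=O(d^{-1/4})$. Both $K_i$ and $q_m^{-1}$ are at least $1/117$, and so $\|K_i^{-1/2}\#s-q_m^{1/2}s\|_2=O(d^{-1/4})$. Proposition \ref{DLR} completes the proof.
\end{proof}

\begin{remarks}
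(1) In the variables of \eqref{YM}, the large $N$ law of $((2dg)^{1/4}B_i)_{i=1}^d$ tends to $\tau_0$ as $g\to\infty$. By Corollary \ref{cor}\,(3) this limit is not commutative. Corollary \ref{cor}\,(4) agrees with the Gaussian behavior at leading order in $1/d$ predicted in \cite{HNT}.

(2) By Theorem \ref{main}\,(3), the free entropy of $\tau_m$ does not change if $\limsup$ is replaced with $\liminf$ in its definition. Let $\pi_R$ be the free pressure and $\eta_R$ the $\eta$-entropy of \cite{Hiai}, with the normalizations used here. From $\chi(\tau_m)\le\eta_R(\tau_m)\le\tau_m(h_m)+\pi_R(h_m)$ we get equality throughout. So $\tau_m$ is an equilibrium tracial state in the sense of \cite{Hiai,HU}, and $\chi(\tau_m)=\eta_R(\tau_m)$. The corresponding examples in \cite[\S\S4.3]{HU} are small perturbations of the Gaussian potential.

(3) The results of \S3 on conditional semicircularity hold for every $d\ge4$. The size of $d$ is used only to absorb the error terms in Theorems \ref{apriori} and \ref{unique}. We do not know whether Theorem \ref{main} holds for all $d\ge3$. Nor do we know whether the cut-off can be removed at $m=0$ before letting $N\to\infty$; this would require a version of Theorem \ref{apriori} for finite $N$.
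\end{remarks}

\end{document}
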